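\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ii}{{\rm i}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem*}{Problem}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Least area and vortices in flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{area-minimizing hypersurfaces mod $p$, flat tori, vortices, Delaunay polytopes}
\subjclass[2020]{Primary 49Q05, 53A10; Secondary 11H55}


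\begin{abstract}
  We prove that every area-minimizing hypersurface mod $2$ in a flat torus is
  flat, in all dimensions and for all lattices.  The same holds mod $4$.  Up to
  dimension four, we also determine the least area in every homology class of
  hypersurfaces mod $p$, for every $p$.  It is always attained by flat
  hypersurfaces, although a soap film with triple junctions can tie with them.
  For this second result, we regard the junctions as quantized vortices and
  reduce the problem to a question on Delaunay polytopes.
\end{abstract}

\maketitle

In 2006, Ros~\cite{ros2006} classified the least area surfaces mod $2$ in the
quotients of $\R^3$ by one or two translations.  The only nonflat surfaces on
his list are quotients of the helicoid and of Scherk's doubly periodic surface.
His method is the second variation of area.  For three translations, this
method restricts the topology but cannot identify the minimizers, because the
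nonorientable quotients of Schwarz' P and D surfaces are
stable~\cite{ross1992}.  One is left with the following problem, which makes
sense in every dimension and for every modulus.

\begin{problem*}
  In a flat torus, can a hypersurface mod $p$ have less area than all the flat
  hypersurfaces in its homology class?
\end{problem*}

With integer coefficients the answer is no, since a constant form calibrates
the flat representative.  Mod $p$, one can no longer integrate forms: the
hypersurface may be one-sided, and $p$ of its sheets may end on a common
junction~\cite{taylor1973, delellis2021}.  For rectangular tori it suffices to
count intersections with the coordinate circles.  For general lattices we have
not found an answer in the literature, even for surfaces mod $2$ in dimension
three.  See~\cite{liu2025} for a comparison of integral and mod $p$ minimizers
in general manifolds.

In this note we solve the problem for $p=2$ and $p=4$ in all dimensions, and
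for all $p$ in dimensions at most four.  In each of these cases the answer is
no.  We do not solve the remaining cases, for which we prove only that the flat
area is optimal up to a factor of $\sqrt2$.

In Section~\ref{sec:vortex}, we describe a hypersurface mod $p$ as a velocity
field with quantized circulation, whose vortices are the junctions.  The
results are stated in Section~\ref{sec:mainresult} and illustrated in
Section~\ref{sec:example}.  The proofs occupy Section~\ref{sec:proof}, except
for one fact about lattices, which is proved in the appendix.

\medskip

The closest earlier work is the recent sharp Buser inequality~\cite{buser2026},
which solves the isoperimetric problem at half volume in every flat torus; see
also~\cite{milman2026}.  Applied to a double cover, it gives the least area in
some mod $2$ classes, but not in all of them (Remark~\ref{rmk:buser}).  Our
theorem for $p=2$ rests on a twisted counterpart of that inequality.  Its
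ingredients are classical: a test function of P\'olya~\cite{polya1960}, the
volume comparison of Heintze and Karcher~\cite{heintze1978}, and Gromov's
observation~\cite{gromov1980} that nearest points on a minimizer are regular.
For general $p$ we use a different argument, which combines integral geometry
with theorems of Erdahl~\cite{erdahl1992} and Sperner~\cite{sperner1928}.

\section{Hypersurfaces and vortices}\label{sec:vortex}

We refer to~\cite{ambrosio2000, giusti1984} for sets of finite perimeter.

Let $\T=\R^n/\Lambda$ be a flat torus of dimension $n\ge2$ and volume $|\T|$,
and let
\[
  \Lambda^*=\{k\in\R^n \mid k\cdot\ell\in\Z \text{ for all } \ell\in\Lambda\}
\]
be the dual lattice.  Fix an integer $p\ge2$ and write $\Z_p=\Z/p\Z$.
Poincar\'e duality identifies $H_{n-1}(\T;\Z_p)$ with $\Lambda^*/p\Lambda^*$.
A homology class $c$ is therefore a coset, and we put
\[
  \|c\|=\min\{|k| \mid k\in c\}.
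\]

A \emph{hypersurface mod $p$} in the class $c=k+p\Lambda^*$ is given by a
function $u\colon\R^n\to\Z_p$ whose level sets have locally finite perimeter,
and such that
\begin{equation}\label{eq:twist}
  u(x+\ell)=u(x)+k\cdot\ell, \qquad \forall \ell\in\Lambda.
\end{equation}
The jump set of $u$ is periodic, so it projects to a rectifiable set
$\Sigma\subset\T$.  Choose a Borel unit normal $\nu$ along $\Sigma$, and let
$m$ be the integer in $(-p/2,p/2]$ that represents the jump of $u$ in the
direction $\nu$.  The area and the \emph{density} of the hypersurface are
\[
  \area(u)=\int_\Sigma |m|\,d\HH^{n-1}
  \quad\text{and}\quad
  \alpha(u)=\area(u)/|\T|.
\]
This is the usual mass of flat cycles mod $p$~\cite[4.2.26]{federer1969}: the
lift of such a cycle bounds an $n$-chain in $\R^n$, and $u$ is the multiplicity
of that chain.  We say that $u$ is \emph{minimizing} if it has the least area
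in its class.

For every $k\in c$, the function $u(x)=\lfloor k\cdot x\rfloor \bmod p$ gives a
union of parallel flat subtori with density $|k|$.  Hence the problem asks
whether $\alpha(u)\ge\|c\|$ for all $u$ in the class $c$.

\medskip

Now regard $u/p$ as a phase with values in $\R/\Z$.  Its velocity field
$J=m\nu/p$ is concentrated on $\Sigma$.  The circulation of $J$ around a
junction of $p$ sheets is $\pm1$, so the junctions are unit vortices.  The next
definition records the only property of $J$ that we need.

Let $L$ be a lattice in a real vector space $E$, and let $v\in E$.  A linear
form on $E$ is \emph{integral} if it takes integer values on $L$.  Let $J$ be
an integrable function from some measure space to $E$.  We say that $J$ is
\emph{quantized by $v+L$} if, for every integral form $\ell$, there is an
integrable function $w$ on a probability space such that
\begin{equation}\label{eq:quantized}
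  w\in\ell(v)+\Z \ \text{ a.e.}, \qquad
  \int w=\int\ell(J), \qquad
  \int|w|\le\int|\ell(J)|.
\end{equation}
For $L=\Lambda^*$, the integral forms are the vectors of $\Lambda$.

\begin{lemma}\label{lem:quantized}
  The following fields are quantized by $v+\Lambda^*$.
  \begin{enumerate}
    \item The field $J=m\nu/p$ on $(\Sigma,\HH^{n-1}/|\T|)$, where $u$
      satisfies~\eqref{eq:twist} and $v=k/p$.
    \item The field $J=\overline\psi\,\nabla\psi/2\pi\ii$ on $(\T,dx/|\T|)$,
      where $\psi\in W^{1,1}_{\rm loc}(\R^n;\mathbb{C})$ satisfies
      \begin{equation}\label{eq:bloch}
        |\psi|=1 \quad\text{and}\quad
        \psi(x+\ell)=e^{2\pi\ii\,v\cdot\ell}\psi(x), \qquad \forall\ell\in\Lambda.
      \end{equation}
  \end{enumerate}
\end{lemma}

\begin{proof}
  Fix $\ell\in\Lambda\setminus\{0\}$.  In both cases, the probability space is
  $(\T,dx/|\T|)$, and $w(x)$ is the circulation along the closed geodesic
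  $x+t\ell$, $0\le t<1$.

  In case (1), let $w(x)$ be the sum of $\sign(\nu\cdot\ell)\,m/p$ over the
  times $t$ at which this geodesic meets $\Sigma$.  By the slicing theory of BV
  functions~\cite[\S 3.11]{ambrosio2000}, for almost every $x$ the function
  $t\mapsto u(x+t\ell)$ is piecewise constant, and jumps exactly at these
  times, by $\sign(\nu\cdot\ell)\,m$.  Then~\eqref{eq:twist} gives
  $w(x)\in v\cdot\ell+\Z$.  The map $\Sigma\times[0,1)\to\T$,
  $(y,t)\mapsto y-t\ell$, has Jacobian $|\nu\cdot\ell|$, so the area formula
  gives the other two statements in~\eqref{eq:quantized}.

  In case (2), let $w(x)=\int_0^1 J(x+t\ell)\cdot\ell\,dt$.  As $\psi$ is
  absolutely continuous on almost every line parallel to $\ell$, we have
  $e^{2\pi\ii w(x)}=\psi(x+\ell)/\psi(x)$ for almost every $x$.  The other two
  statements follow from Fubini's theorem.
\end{proof}

\section{Main results}\label{sec:mainresult}

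We begin with the classical case of unoriented hypersurfaces.

\begin{theorem}[Hypersurfaces mod $2$]\label{thm:two}
  Let $\T$ be a flat torus of any dimension $n\ge2$, and let
  $c\in H_{n-1}(\T;\Z_2)$ be a nonzero class.  Then:
  \begin{enumerate}
    \item The least area in $c$ is $|\T|\,\|c\|$.
    \item The minimizers are exactly the connected flat hypersurfaces
      orthogonal to a shortest vector of $c$.
  \end{enumerate}
\end{theorem}

In particular, no one-sided hypersurface of a flat torus is minimizing, and the
minimizers have no singularities, even when $n\ge8$.

\begin{theorem}[Hypersurfaces mod $4$]\label{thm:four}
  In a flat torus of any dimension $n\ge2$, the least area in a class
  $c\in H_{n-1}(\T;\Z_4)$ is $|\T|\,\|c\|$, and every minimizer is a finite
  union of flat subtori.
\end{theorem}

In low dimensions we can treat every modulus.

\begin{theorem}[Hypersurfaces mod $p$]\label{thm:low}
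  Let $\T$ be a flat torus of dimension $2\le n\le4$, let $p\ge2$, and let
  $c\in H_{n-1}(\T;\Z_p)$ be a nonzero class.  Then:
  \begin{enumerate}
    \item The least area in $c$ is $|\T|\,\|c\|$.
    \item If the shortest vector of $c$ is unique up to sign, then every
      minimizer is a finite union of flat subtori orthogonal to it.
  \end{enumerate}
\end{theorem}

For almost every lattice, two vectors of $\Lambda^*$ have the same length only
if they are equal or opposite.  So in almost every flat torus of dimension at
most four, all minimizers are flat, for all $p$ at once.
Example~\ref{ex:honeycomb} shows that ``almost'' cannot be omitted.

The same proof shows that unit vortices, however arranged, cannot bring the
mean speed of a flow below that of the slowest uniform flow with the same
circulations modulo $1$.

\begin{theorem}[Vortex fields]\label{thm:vortex}
  Let $2\le n\le4$ and $v\in\R^n$.  Every
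  $\psi\in W^{1,1}_{\rm loc}(\R^n;\mathbb{C})$ that satisfies~\eqref{eq:bloch}
  has
  \[
    \frac1{|\T|}\int_\T|\nabla\psi|\ge2\pi\dist(v,\Lambda^*).
  \]
\end{theorem}

For smooth $\psi$ this is obvious, since the mean velocity then lies in
$v+\Lambda^*$.  In the presence of vortices the mean velocity may vanish.

\medskip

We have not determined the least area when $n\ge5$ and $p\notin\{2,4\}$; see
Remark~\ref{rmk:five}.  In these cases we have the following bound, whose
constant depends on neither $n$ nor $p$.

\begin{theorem}[The remaining cases]\label{thm:general}
  For all $n\ge2$ and $p\ge2$, every hypersurface mod $p$ in a class $c$ has
  area at least $|\T|\,\|c\|/\sqrt2$.
\end{theorem}

\begin{remark}\label{rmk:buser}
  A hypersurface in a nonzero class $c=k+2\Lambda^*$ lifts to the boundary of a
  region of half volume in a double cover of $\T$, whose dual lattice is
  $\Lambda^*+\Z k/2$.  The isoperimetric theorem of~\cite{buser2026} then
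  bounds its density below by $\min(\|c\|,2\mu)$, where $\mu$ is the length of
  a shortest nonzero vector of $\Lambda^*$.  This gives
  Theorem~\ref{thm:two}(1) when $\|c\|\le2\mu$.  In general the ratio
  $\|c\|/\mu$ is unbounded.
\end{remark}

\section{Examples}\label{sec:example}

\begin{example}[Schwarz' D surface]
  The nonorientable quotient of the D surface lies in the cubic torus
  $\R^3/\Z^3$.  Each of the three unit translations exchanges the two
  labyrinths, so its class mod $2$ is that of $(1,1,1)$.  It is stable, and its
  area is approximately $1.919$.  The minimizers in this class are the flat
  tori orthogonal to one of the four diagonals of the cube, of area
  $\sqrt3\approx1.732$.  By Theorem~\ref{thm:two}, no deformation of the
  surface and of the lattice can reverse this comparison. \qed
\end{example}

\begin{example}[Crossing sheets]
  In $\R^2/\Z^2$, let $u(x)=2\lfloor x_1+x_2\rfloor \bmod 4$.  This is a closed
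  diagonal with multiplicity two, and it minimizes in the class of $(2,2)$.
  The two diagonals together, each with multiplicity one, represent the same
  class and have the same length $2\sqrt2$.  So the subtori in
  Theorem~\ref{thm:four} need not be parallel. \qed
\end{example}

\begin{example}[The honeycomb]\label{ex:honeycomb}
  Let $\Lambda$ be generated by $(1,0)$ and $(1/2,\sqrt3/2)$, and take $p=3$
  and $k=(2,0)\in\Lambda^*$.  The class $c$ of $k$ has three shortest vectors,
  of length $2$.  Set $u=k\cdot\ell \bmod 3$ on the Voronoi hexagon of each
  $\ell\in\Lambda$.  Then $\Sigma$ consists of three segments of length
  $1/\sqrt3$ that join two triple junctions.  The junctions form a pair of
  opposite vortices, and the mean velocity is zero.  Since $|\T|=\sqrt3/2$, we
  have
  \[
    \area(u)=\sqrt3=|\T|\,\|c\|.
  \]
  By Theorem~\ref{thm:low}, the honeycomb is minimizing.  So is its product
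  with a circle, which is a soap film with two triple lines in a flat
  $3$-torus. \qed
\end{example}

\section{Proofs}\label{sec:proof}

\subsection{Hypersurfaces mod 2}

We prove Theorem~\ref{thm:two}.  Fix $k\in c$.  Let $\hat\T$ be the quotient of
$\R^n$ by $\{\ell\in\Lambda\mid k\cdot\ell\in2\Z\}$.  It is a double cover of
$\T$, with deck translation $\sigma$.  A hypersurface in $c$ is the same as a
set of finite perimeter in $\hat\T$ that $\sigma$ maps to its complement, and
its area is half the perimeter.  A minimizer exists by BV compactness.

Consider any minimizer.  Let $\alpha$ be its density, so that
$\alpha\le\|c\|$, and let $\hat\Sigma\subset\hat\T$ be the support of its
perimeter measure.  We represent the set by an open set $\Omega$ such that
$\hat\T$ is the disjoint union of $\Omega$, $\sigma\Omega$ and $\hat\Sigma$.

Any modification of $\Omega$ in a small ball $B$ can be accompanied by the
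opposite modification in $\sigma B$.  Hence $\Omega$ minimizes perimeter in
small balls.  By the regularity theory~\cite{giusti1984}, $\hat\Sigma$ is a
smooth minimal hypersurface outside a closed $\HH^{n-1}$-null set.  Thus
\[
  |\Omega|=|\T| \quad\text{and}\quad \HH^{n-1}(\hat\Sigma)=2\alpha|\T|.
\]

Let $d=\dist(\cdot,\hat\Sigma)$.  Take $x\in\Omega$ and a nearest point
$y\in\hat\Sigma$.  A tangent cone of $\hat\Sigma$ at $y$ is minimizing and lies
in a half-space, so it is a hyperplane, and $y$ is a regular point.  Therefore
$x=y+d(x)\nu(y)$, where $\nu$ is the normal pointing into $\Omega$.  Moreover,
the principal curvatures at $y$ satisfy $1-d(x)\kappa_i\ge0$.  The map
$(y,r)\mapsto y+r\nu(y)$ has Jacobian $\prod_i(1-r\kappa_i)$.  Since
$\sum_i\kappa_i=0$, the inequality of arithmetic and geometric means bounds
this product by $1$ wherever its factors are nonnegative.  By the area formula,
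the function
\[
  M(t)=|\{x\in\Omega\mid d(x)<t\}|
\]
is Lipschitz with constant $2\alpha|\T|$.

Now put
\[
  \phi=\frac{\pi}{2|\T|}\,M\circ d, \qquad
  f=\begin{dcases}
    \sin\phi & \text{on } \Omega\cup\hat\Sigma,\\
    -\sin\phi & \text{on } \sigma\Omega.
  \end{dcases}
\]
The function $f$ is Lipschitz, vanishes exactly on $\hat\Sigma$, and satisfies
$f\circ\sigma=-f$.  Since $M$ is the continuous distribution function of $d$,
the values of $\phi$ on $\Omega$ are uniformly distributed in $[0,\pi/2]$.  So
$\sin^2\phi$ and $\cos^2\phi$ have the same integral.  We also have
$|\nabla\phi|\le\pi\alpha$ almost everywhere.  Finally, the Fourier series of
$f$ involves only the functions $e^{\pi\ii\,k'\cdot x}$ with $k'\in c$.  Hence
\begin{equation}\label{eq:rayleigh}
  \pi^2\|c\|^2\int_{\hat\T}f^2
  \le\int_{\hat\T}|\nabla f|^2
  \le\pi^2\alpha^2\int_{\hat\T}\cos^2\phi
  =\pi^2\alpha^2\int_{\hat\T}f^2 .
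\end{equation}
This proves that $\alpha=\|c\|$, which is (1).

Both inequalities in~\eqref{eq:rayleigh} are now equalities.  Write
$\lambda=\pi^2\alpha^2$.  The first equality says that $f$ is a trigonometric
polynomial with $\Delta f=-\lambda f$.  The second says that
$|\nabla f|^2+\lambda f^2=\lambda$ almost everywhere, hence everywhere.  Taking
the Laplacian, we find
\[
  0=\tfrac12\Delta\big(|\nabla f|^2+\lambda f^2\big)=|\nabla^2f|^2-\lambda^2f^2 .
\]
So $\nabla f\ne0$ and $\nabla^2f=0$ along $\hat\Sigma=\{f=0\}$, which is
therefore smooth, embedded and totally geodesic.

It follows that $\Sigma$ consists of $r$ disjoint flat subtori, orthogonal to a
common primitive vector $k_0\in\Lambda^*$.  Its class is that of $rk_0$, and
its density is $r|k_0|$.  As $c\ne0$, the number $r$ is odd and $k_0\in c$.
Then $r|k_0|=\|c\|$ forces $r=1$ and $|k_0|=\|c\|$.  Conversely, a shortest
vector of $c$ is primitive, and a subtorus orthogonal to it lies in $c$ and has
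density $\|c\|$.  This proves (2). \qed

\subsection{Hypersurfaces mod 4}

We prove Theorem~\ref{thm:four}.  We may assume that $c=k+4\Lambda^*$ is
nonzero.  For $u$ in this class, consider
\[
  u_0=\lfloor u/2\rfloor \bmod 2
  \quad\text{and}\quad
  u_1=\lfloor(u+1)/2\rfloor \bmod 2 .
\]
These are hypersurfaces mod $2$ for the lattice
$\{\ell\in\Lambda\mid k\cdot\ell\in2\Z\}$, whose dual is $\Lambda^*+\Z k/2$.
Their class is
\[
  \tfrac12k+2\Lambda^*+\Z k=\tfrac12\big(c\cup(-c)\big),
\]
and its norm is $\|c\|/2$.  A jump of $u$ by $\pm1$ changes exactly one of
$u_0$ and $u_1$, while a jump by $2$ changes both.  Theorem~\ref{thm:two} gives
\[
  \alpha(u)=\alpha(u_0)+\alpha(u_1)\ge\|c\| .
\]
In case of equality, $u_0$ and $u_1$ are both flat, and the jump set of $u$ is
the union of their jump sets. \qed

\subsection{From vortices to helicoids}

We prove Theorem~\ref{thm:general}.  Assume that $c\ne0$, and let $k$ be a
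shortest vector of $c$.  Put $v=k/p$ and $h=|v|/\sqrt8$, so that $v$ is a
shortest vector of $v+\Lambda^*$.  For $u$ in the class $c$, define
\[
  U(x,z)=\big\lfloor 2\big(u(x)/p+hz\big)\big\rfloor \bmod 2,
  \qquad (x,z)\in\R^n\times\R .
\]
The jump set of $U$ consists of two parallel multigraphs of the phase, which
form a double spiral staircase around each vortex.  This is a piecewise flat
version of the double multigraphs in~\cite{traizet2005, chen2022}.

The function $U$ is a hypersurface mod $2$ for the lattice
\[
  \{(\ell,z)\in\Lambda\times\R \mid 2(v\cdot\ell+hz)\in\Z\},
\]
whose dual is generated by $\Lambda^*\times\{0\}$ and $(2v,2h)$.  Its class
consists of the vectors
\[
  2(jv+k',\,jh), \qquad j \text{ odd},\quad k'\in\Lambda^* .
\]
Those with $j=\pm1$ have length at least $2\sqrt{|v|^2+h^2}=6h$.  Those with
$|j|\ge3$ also have length at least $6h$.  So $\alpha(U)\ge6h$ by
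Theorem~\ref{thm:two} in dimension $n+1$.

The horizontal part of the jump set of $U$ has density $2h$.  Above a point of
$\Sigma$, the two traces of $U$ are square waves in $z$, shifted by $|m|/p$
times their period.  They disagree on a fraction $2|m|/p$ of the vertical line.
Hence $\alpha(U)=2h+2\alpha(u)/p$, and we obtain
$\alpha(u)\ge2ph=\|c\|/\sqrt2$. \qed

\subsection{Odd circuits}

We turn to Theorems~\ref{thm:low} and~\ref{thm:vortex}.  From here on, $J$ is
a field with values in $E$ that is quantized by $v+L$.  We first bound its mean
speed for a special family of metrics.

\begin{lemma}\label{lem:odd}
  Let $N\ge3$ be odd.  Let $\ell_1,\ldots,\ell_N$ be integral forms and
  $t_1,\ldots,t_N$ be positive numbers such that
  \[
    \sum_i\ell_i=0, \qquad \sum_it_i=1, \qquad
    \ell_i(v)\in-\frac{1-t_i}{2}+\Z .
  \]
  Put $Q=\sum_i\ell_i^2/t_i$ and $D=\sum_i1/t_i-1$.  Then
  $\int\sqrt{Q(J)}\ge\sqrt D/2$.
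\end{lemma}

\begin{proof}
  For $0<t<1$, we have
  \begin{equation}\label{eq:chord}
    |w|\ge tw+\frac{1-t^2}{2}, \qquad \forall w\in-\frac{1-t}2+\Z .
  \end{equation}
  Indeed, the two sides agree at the consecutive points $-(1-t)/2$ and
  $(1+t)/2$, and the left-hand side is convex.  Apply this to the function $w$
  that~\eqref{eq:quantized} associates with $\ell_i$, integrate, divide by
  $t_i$, and sum over $i$.  The linear terms cancel because $\sum_i\ell_i=0$,
  which leaves
  \begin{equation}\label{eq:crofton}
    \int\sum_i\frac{|\ell_i(J)|}{t_i}\ge\sum_i\frac{1-t_i^2}{2t_i}=\frac D2 .
  \end{equation}

  Now fix $x\in E$.  Choose signs $\epsilon_i=\pm1$ such that
  $|\ell_i(x)|=\epsilon_i\ell_i(x)$, and let $s=\sum_i\epsilon_i$.  Since $N$
  is odd, $s^2\ge1$.  Therefore
  \[
    \sum_it_i\Big(\frac{\epsilon_i}{t_i}-s\Big)^2=\sum_i\frac1{t_i}-s^2\le D,
  \]
  and the Cauchy--Schwarz inequality gives
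  \[
    \sum_i\frac{|\ell_i(x)|}{t_i}
    =\sum_i\Big(\frac{\epsilon_i}{t_i}-s\Big)\ell_i(x)
    \le\sqrt{D\,Q(x)} .
  \]
  Together with~\eqref{eq:crofton}, this proves the lemma.
\end{proof}

\subsection{Reduction to odd circuits}

We keep the coset $v+L$ fixed and vary the metric.  Let $\mathcal C$ be the set
of positive semidefinite quadratic forms $Q$ on $E$ such that
\[
  Q(x)\ge Q(v), \qquad \forall x\in v+L .
\]
It is a closed convex cone that contains no line.  So each of its elements is a
finite sum of \emph{extreme} elements, that is, elements that span extreme
rays.  To find them we need the following fact, which is proved in
Appendix~\ref{app:cuts}.

\begin{proposition}\label{prop:cuts}
  Let $1\le\dim E\le4$.  Let $S$ be a polynomial of degree at most two that is
  nonnegative on $v+L$, and whose zeros in $v+L$ affinely span $E$.  Then $S$
  is a finite sum $\sum_ia_i\,y_i(y_i-1)$, where $a_i>0$ and the $y_i$ are
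  nonconstant affine functions with integer values on $v+L$.
\end{proposition}

\begin{proposition}\label{prop:main}
  If $\dim E\le4$, then every $Q\in\mathcal C$ satisfies
  \begin{equation}\label{eq:main}
    \int\sqrt{Q(J)}\ge\sqrt{Q(v)} .
  \end{equation}
\end{proposition}

\begin{proof}
  We use induction on $n=\dim E$, the case $n=0$ being trivial.  The triangle
  inequality for integrals with values in $\R^2$ gives
  \[
    \Big(\int\sqrt{Q_1(J)+Q_2(J)}\Big)^2\ge
    \Big(\int\sqrt{Q_1(J)}\Big)^2+\Big(\int\sqrt{Q_2(J)}\Big)^2 .
  \]
  So~\eqref{eq:main} is preserved under sums, and we may assume that $Q$ is
  extreme.

  \smallskip
  \emph{Degenerate forms.}  Suppose that $\ker Q\ne0$.  The closure of the
  image of $\ker Q$ in $E/L$ is a subtorus.  Let $H\ne0$ be its tangent space.
  The image of $L$ in $E/H$ is a lattice, and the image $\bar J$ of $J$ is
  quantized by the image of $v+L$.  By continuity, $Q\ge Q(v)$ on $v+L+H$.
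  Hence the quadratic form $\bar Q(x+H)=\min_{x+H}Q$ attains its minimum over
  the image of $v+L$ at $v+H$, and this minimum is $Q(v)$.  Since
  $Q(J)\ge\bar Q(\bar J)$, the induction hypothesis gives~\eqref{eq:main}.

  From now on $Q$ is positive definite.  If $n=1$, then $Q$ is a multiple of
  $\ell^2$, where $\ell$ generates the integral forms.  Every
  $w\in\ell(v)+\Z$ satisfies $|w|\ge|\ell(v)|$, so~\eqref{eq:main} follows
  from~\eqref{eq:quantized}.  Assume then that $2\le n\le4$.

  \smallskip
  \emph{Counting shortest vectors.}  Consider the finite set
  \[
    V=\{x\in v+L\mid Q(x)=Q(v)\}.
  \]
  Off $V$, the function $Q-Q(v)$ on $v+L$ is bounded below by a positive
  multiple of $1+Q$.  So if a quadratic form $P$ is constant on $V$, then
  $Q\pm\varepsilon P\in\mathcal C$ for small $\varepsilon$, and $P$ must be
  proportional to $Q$.  Being constant on $V$ amounts to $|V|-1$ linear
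  conditions on $P$.  Hence
  \begin{equation}\label{eq:count}
    |V|\ge n(n+1)/2 .
  \end{equation}
  Two points of $V$ are never congruent modulo $2L$, for their midpoint would
  be a shorter vector of $v+L$.  An affine hyperplane therefore contains at
  most $2^{n-1}$ points of $V$.  As $2^{n-1}<n(n+1)/2$ for $n=2,3,4$, the set
  $V$ affinely spans $E$.

  \smallskip
  \emph{Finding a circuit.}  By Proposition~\ref{prop:cuts}, we can write
  \begin{equation}\label{eq:cuts}
    Q-Q(v)=\sum_{i=1}^Na_i\,y_i(y_i-1), \qquad y_i=\ell_i+\rho_i,
  \end{equation}
  with nonzero integral forms $\ell_i$ and constants $\rho_i$.  Replacing $y_i$
  by $1-y_i$ if necessary, we may assume that $t_i:=1-2\rho_i\ge0$.  Each term
  of~\eqref{eq:cuts} is nonnegative on $v+L$, so $y_i\in\{0,1\}$ on $V$.  The
  quadratic and linear parts of~\eqref{eq:cuts} read
  \[
    Q=\sum_ia_i\ell_i^2 \quad\text{and}\quad \sum_ia_it_i\ell_i=0 .
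  \]

  Let $(b_i)$ be any nonnegative solution of $\sum_ib_it_i\ell_i=0$.  The
  polynomial $\sum_ib_iy_i(y_i-1)$ has no linear part, is nonnegative on $v+L$,
  and vanishes at $v$.  So it equals $Q_b-Q_b(v)$, where
  $Q_b=\sum_ib_i\ell_i^2$ belongs to $\mathcal C$.  The same applies to
  $(a_i-\varepsilon b_i)$ for small $\varepsilon>0$.  As $Q$ is extreme, $Q_b$
  is proportional to $Q$.

  We may thus replace $(a_i)$ by a nonzero nonnegative solution of minimal
  support, and discard the other indices.  The linear relations among the
  $t_i\ell_i$ then form a space of dimension one, since a second relation could
  be used to shrink the support.  If some $t_i$ were zero, we would have $N=1$,
  and $Q$ would be degenerate.  So all $t_i$ are positive.  Since the $\ell_i$
  span the dual of $E$, we conclude that $N=n+1$.

  \smallskip
  \emph{The circuit is odd.}  The function $\sum_ia_it_iy_i$ is constant, and
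  its coefficients are positive.  Hence $x\mapsto\{i\mid y_i(x)=1\}$ maps $V$
  injectively to a family of subsets of $\{1,\ldots,N\}$, none of which
  contains another.  By Sperner's theorem~\cite{sperner1928}, such a family has
  at most $\binom{N}{\lfloor N/2\rfloor}$ members.  Equality holds only for the
  family of all subsets of size $r$, where $r=\lfloor N/2\rfloor$ or
  $r=\lceil N/2\rceil$.

  For $n=2,3,4$, Sperner's bound is $3,6,10$.  These are exactly the lower
  bounds~\eqref{eq:count}, so equality holds.  Any $r$ of the numbers $a_it_i$
  then have the same sum, and as $0<r<N$, these numbers are all equal.  Rescale
  $Q$ so that $a_it_i=1$.  Then $\sum_i\ell_i=0$ and $\sum_iy_i=r$.  Evaluating
  at the origin, we obtain
  \[
    0<\sum_it_i=N-2r\le1 .
  \]
  So $N=2r+1$ and $\sum_it_i=1$.  Moreover, $\ell_i(v)\in-\rho_i+\Z$ with
  $\rho_i=(1-t_i)/2$.  We are now in the situation of Lemma~\ref{lem:odd}.
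  Finally, \eqref{eq:cuts} at the origin gives
  \[
    Q(v)=\sum_i\frac{\rho_i(1-\rho_i)}{t_i}=\sum_i\frac{1-t_i^2}{4t_i}=\frac D4,
  \]
  so the conclusion of the lemma is~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:low} and~\ref{thm:vortex}]
  Take $E=\R^n$ and $L=\Lambda^*$, and replace $v$ by a shortest vector of
  $v+\Lambda^*$.  Then the Euclidean form belongs to $\mathcal C$.  By
  Proposition~\ref{prop:main}, both fields in Lemma~\ref{lem:quantized} satisfy
  $\int|J|\ge|v|$.  For the second field, this is Theorem~\ref{thm:vortex}.
  For the first, it reads $\alpha(u)/p\ge\|c\|/p$, which proves
  Theorem~\ref{thm:low}(1).

  Now assume that all vectors of $v+\Lambda^*$ other than $\pm v$ are strictly
  longer than $v$.  Let $P(x)$ be the squared distance from $x$ to the line
  $\R v$.  For small $\varepsilon>0$, the form $|x|^2-\varepsilon P(x)$ still
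  belongs to $\mathcal C$.  If $u$ is minimizing, then
  \[
    \int\sqrt{|J|^2-\varepsilon P(J)}\ge|v|=\int|J| ,
  \]
  so $\nu$ is parallel to $v$ almost everywhere on $\Sigma$.  The indicator
  functions of the level sets of $u$ therefore have zero derivative in all
  directions orthogonal to $v$.  Hence $u$ is a step function of $v\cdot x$,
  which proves Theorem~\ref{thm:low}(2).
\end{proof}

\begin{remark}\label{rmk:five}
  For $n=5$, Sperner's bound is $20$, whereas~\eqref{eq:count} gives only $15$,
  and other configurations appear.  For instance, take
  $\Lambda^*=\{k\in\Z^6\mid\sum_ik_i=0\}$ and the class of
  $(2,2,-1,-1,-1,-1)$ mod $3$, which has $15$ shortest vectors.
  Applying~\eqref{eq:chord} with $t=1/3$ to the six coordinates yields
  $\alpha(u)\ge(\sqrt8/3)\|c\|$.  We do not know whether $\alpha(u)\ge\|c\|$ in
  this class.
\end{remark}

\appendix

\section{Proof of Proposition~\ref{prop:cuts}}\label{app:cuts}

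The proposition belongs to Erdahl's theory of polynomials that are nonnegative
on a lattice~\cite{erdahl1992}.  For completeness, we deduce it from the known
fact that there are no perfect Delaunay polytopes in dimensions two to five.

\begin{theorem*}[{\cite{erdahl1992}; see also~\cite[Chapter~16]{deza1997} and~\cite{dutour2017}}]
  Let $f$ be a quadratic polynomial on $\R^d$, $d\ge1$, with positive definite
  quadratic part, that is nonnegative on $\Z^d$.  Suppose that its zeros in
  $\Z^d$ affinely span $\R^d$, and that every polynomial of degree at most two
  vanishing at these zeros is a multiple of $f$.  Then $d=1$ or $d\ge6$.
\end{theorem*}

The polynomials of degree at most two that are nonnegative on $v+L$ form a
closed convex cone containing no line.  So $S$ is a finite sum of extreme
elements of this cone.  Let $f\ne0$ be one of them.  We must show that
$f=a\,y(y-1)$, with $a$ and $y$ as in the proposition.

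Choose a finite set $V\subset v+L$ of zeros of $S$ that affinely spans $E$.
Then $f$ vanishes on $V$.  Let $q$ denote the quadratic part of $f$, as well as
the associated bilinear form.  For $x\in V$ and $z\in L$, we have
$0\le f(x\pm z)=q(z)\pm df_x(z)$, so
\begin{equation}\label{eq:differential}
  |df_x(z)|\le q(z).
\end{equation}
In particular, $q$ is positive semidefinite.  Comparing two points $x,x'\in V$,
we get
\[
  |q(x-x',z)|\le q(z), \qquad \forall z\in L .
\]
The differences $x-x'$ span $E$.  So the maximum of the left-hand side over
$x,x'\in V$ is a seminorm in $z$ with the same kernel as $q$, and it is at
least $\delta\sqrt{q(z)}$ for some $\delta>0$.  It follows that every $z\in L$
satisfies $q(z)=0$ or $q(z)\ge\delta^2$.

Hence the image of $L$ in $E/\ker q$ is discrete.  It is therefore a lattice,
and $L\cap\ker q$ spans $\ker q$.  By~\eqref{eq:differential}, $f$ is invariant
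under translations by $\ker q$.  It descends to a polynomial $\bar f$ on
$E/\ker q$ with positive definite quadratic part.  This quotient is not a
point, since $f$ is nonzero and has a zero.

Let $X$ be the image of $v+L$ in the quotient.  The zeros of $\bar f$ in $X$
affinely span the quotient.  Let $g$ be a polynomial of degree at most two that
vanishes at these zeros.  At the other points of $X$, the function $\bar f$ is
positive and grows quadratically.  So $\bar f\pm\varepsilon g\ge0$ on $X$ for
small $\varepsilon$.  As $f$ is extreme, $g$ is a multiple of $\bar f$.

By the theorem above, the quotient has dimension one.  Then $X$ is an
arithmetic progression, on which $\bar f$ is nonnegative and has two zeros.
These zeros must be consecutive.  Let $y$ be the affine function that takes the
values $0$ and $1$ at them.  Then $y$ has integer values on $X$, and
$\bar f=a\,y(y-1)$ with $a>0$. \qed

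\begin{thebibliography}{DHMSS21}

\bibitem[AFP00]{ambrosio2000}
L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and
free discontinuity problems}, Oxford University Press, 2000.

\bibitem[CF22]{chen2022}
H.~Chen and D.~Freese, \emph{Helicoids and vortices}, arXiv:2201.13091.

\bibitem[DHMSS21]{delellis2021}
C.~De~Lellis, J.~Hirsch, A.~Marchese, L.~Spolaor, and S.~Stuvard, \emph{Area
minimizing hypersurfaces modulo $p$: a geometric free-boundary problem},
arXiv:2105.08135.

\bibitem[DL97]{deza1997}
M.~Deza and M.~Laurent, \emph{Geometry of cuts and metrics}, Springer, 1997.

\bibitem[Dut17]{dutour2017}
M.~Dutour~Sikiri\'c, \emph{The seven dimensional perfect Delaunay polytopes and
Delaunay simplices}, Canad. J. Math. \textbf{69} (2017), 1143--1168.

\bibitem[Erd92]{erdahl1992}
R.~Erdahl, \emph{A cone of inhomogeneous second-order polynomials}, Discrete
Comput. Geom. \textbf{8} (1992), 387--416.

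\bibitem[Fed69]{federer1969}
H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Giu84]{giusti1984}
E.~Giusti, \emph{Minimal surfaces and functions of bounded variation},
Birkh\"auser, 1984.

\bibitem[Gro80]{gromov1980}
M.~Gromov, \emph{Paul L\'evy's isoperimetric inequality}, IH\'ES preprint,
1980.

\bibitem[HK78]{heintze1978}
E.~Heintze and H.~Karcher, \emph{A general comparison theorem with applications
to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{11} (1978), 451--470.

\bibitem[Liu25]{liu2025}
Z.~Liu, \emph{The Hasse principle for geometric variational problems: an
illustration via area-minimizing submanifolds}, arXiv:2508.21045.

\bibitem[Mil26]{milman2026}
E.~Milman, \emph{Spectral and isoperimetric bounds on flat tori},
arXiv:2608.13052.

\bibitem[P\'ol60]{polya1960}
G.~P\'olya, \emph{Two more inequalities between physical and geometrical
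quantities}, J. Indian Math. Soc. \textbf{24} (1960), 413--419.

\bibitem[Ros06]{ros2006}
A.~Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential
Geom. \textbf{74} (2006), 69--92.

\bibitem[Ross92]{ross1992}
M.~Ross, \emph{Schwarz' P and D surfaces are stable}, Differential Geom. Appl.
\textbf{2} (1992), 179--195.

\bibitem[SB26]{buser2026}
\emph{A sharp Buser inequality on closed manifolds with nonnegative Ricci
curvature}, arXiv:2612.49617.

\bibitem[Spe28]{sperner1928}
E.~Sperner, \emph{Ein Satz \"uber Untermengen einer endlichen Menge}, Math. Z.
\textbf{27} (1928), 544--548.

\bibitem[Tay73]{taylor1973}
J.~E. Taylor, \emph{Regularity of the singular sets of two-dimensional
area-minimizing flat chains modulo $3$ in $\R^3$}, Invent. Math. \textbf{22}
(1973), 119--159.

\bibitem[TW05]{traizet2005}
M.~Traizet and M.~Weber, \emph{Hermite polynomials and helicoidal minimal
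surfaces}, Invent. Math. \textbf{161} (2005), 113--149.

\end{thebibliography}

\end{document}
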